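# The Quantum Kink is a Particle: Isolated Soliton Mass Shells in the Semi-Classical $\phi^4_2$ Field Theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the soliton sector of the double-well $\phi^4_2$ quantum field theory, without spatial cutoff in the interaction and for a small but fixed semi-classical parameter. The sector is described by antiperiodic boundary conditions on a circle whose length tends to infinity. We prove that its energy-momentum spectrum, up to an energy arbitrarily close to the kink-meson threshold, converges to exactly two relativistic mass shells, each of multiplicity one. They correspond to the kink and to the kink with its internal mode excited. In particular, the quantum kink is separated from the rest of the spectrum by a gap which is uniform in the volume. The proof combines Laplace asymptotics on tori of logarithmic size with an induction on scales based on Euclidean invariance. No cluster expansion is used.

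## Introduction

By the correspondence principle, a solution of a classical field equation should leave a trace in the quantized theory when the semi-classical parameter $\varepsilon$ is small. K. Hepp [He] gave this idea a rigorous form by following coherent states along classical trajectories. For self-interacting Bose fields his method was developed in [Do, AZ]. Recently Z. Ammari, J. Malartre and M. Zerzeri [AMZ] obtained an expansion to every order for the spatially cutoff $P(\phi)_2$ model. Their theorem concerns a localized interaction, square integrable classical data, and times below the Ehrenfest time.

The best known prediction of semi-classical field theory lies outside all three restrictions. The equation
$$\partial_t^2u-\partial_x^2u+U'(u)=0,\qquad U(u)=\tfrac12(u^2-1)^2,$$
has a static solution $\tanh x$, the kink, which joins the two vacua $\pm1$. R. Dashen, B. Hasslacher and A. Neveu [DHN] and J. Goldstone and R. Jackiw [GoJ] argued that it becomes a stable relativistic *particle* after quantization, and that its internal vibration gives a second, heavier one. This is a claim about isolated mass shells of a translation invariant theory at fixed $\varepsilon$. An asymptotic expansion of the dynamics or of the lowest energy cannot establish it, because neither excludes spectrum arbitrarily close to the bottom.

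Several parts of this picture are known. The two phases and their mass gap were constructed in [GJS], and soliton sectors in [Fr]. J. Bellissard, J. Fröhlich and B. Gidas [BFG] proved that the bottom of the spectrum in the soliton sector is of order $1/\varepsilon$. One-soliton states were obtained for lattice theories by cluster expansions [FM, Ma]. With a spatial cutoff, S. Aida [Ai] studied low-lying eigenvalues and tunnelling, and D. Stuart [St] derived the mass shift of [DHN] and the kink dynamics in the limit $\varepsilon\to0$. We know of no proof of an isolated soliton mass shell for the continuum $\phi^4_2$ theory.

The aim of this paper is to give one, and to determine the whole spectrum of the kink sector below the threshold for emitting a meson. The result is Theorem 1.2.

Two ideas are taken from elsewhere. The first is that a spectral gap can be propagated to all volumes by reading a torus partition function in its two directions. This is the purity bootstrap of the recent proof of the Haldane gap [OA], see also [Gr], and Subsection 3.1 is a version of it. It does not apply to the kink sector as it stands, since the kink moves freely and that sector has no gap. The second idea, familiar in physics (see [RV] and its references), is that the kink mass governs the splitting of the two vacua on a circle.

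Our main new step uses skew tori to show that the trace of the semigroup *at fixed momentum* is, up to exponentially small errors, a volume-independent transform of this splitting. Since multiplicities are integers, the identity can be iterated over scales.

**Overview of the paper.** Section 1 defines the model and states the results. Section 2 contains the semi-classical analysis, which is needed only on tori of moderate size. Section 3 treats the periodic sector. Section 4 treats the kink sector and completes the proof. Appendix A contains two lemmas on power sums.

## 1. Background and main results

### 1.1. The Hamiltonians

Small oscillations around $\pm1$ have mass $2$, and the kink has energy $S=4/3$. The linearized operator $-\partial_x^2+4-6\operatorname{sech}^2x$ has eigenvalues $0$ and $3$, and continuous spectrum $[4,\infty)$. Let $G$ be the kernel of $(-\Delta+4)^{-1}$ on $\mathbb R^2$.

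For $L\ge1$ and $\alpha\in\{+,-\}$, consider the symmetric Fock space over the functions satisfying $f(x+L)=\alpha f(x)$. Put $\omega=(-\partial_x^2+4)^{1/2}$, and let $\phi$ be the time-zero field with vacuum covariance $\varepsilon(2\omega)^{-1}$. Define
$$H_L^\alpha=\mathrm d\Gamma(\omega)+\int_{\mathbb R}\log\big(1-\alpha e^{-L\sqrt{\nu^2+4}}\big)\frac{d\nu}{2\pi}+\frac1\varepsilon\int_0^L:\!U(\phi)-2\phi^2\!:dx .\tag{1.1}$$
The second term is the Casimir energy of the free field.

Wick ordering always refers to the free field of mass $2$ in infinite volume, so the counterterms depend neither on $L$ nor on $\alpha$. Thus $:\!Q(\phi)\!:$ is the Fock normal ordering of $(e^{\varepsilon d\,\partial^2/2}Q)(\phi)$, where $d=\sum_{n\ne0}\alpha^nG(nL,0)$. Apart from the constant, $\varepsilon H_L^+$ is the Hamiltonian of [AMZ] with the cutoff function replaced by a circle.

These operators are self-adjoint and generate trace class semigroups [GJ, HK]. They commute with the field reflection $\mathcal C=\Gamma(-1)$ and with the translations $\mathcal U(a)=e^{iaP}$. An antiperiodic field must change sign, so $H_L^-$ describes the kink sector. There $\mathcal U(L)=\mathcal C$, and $P$ has spectrum $\frac\pi L\mathbb Z$.

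### 1.2. Partition functions on twisted tori

A *twisted torus* $\mathbb T$ is a lattice $\mathbb L\subset\mathbb R^2$ together with a character $\chi:\mathbb L\to\{\pm1\}$. We write $|\mathbb T|$ for its area. Let $\phi$ now be the Gaussian field with covariance $\varepsilon\sum_\gamma\chi(\gamma)G(\cdot+\gamma)$, and let $V$ be the integral of $:\!U(\phi)-2\phi^2\!:$ over a fundamental domain. For an event $\mathcal A$, set
$$Z(\mathcal A)=Z_0\,\mathbb E\big[1_{\mathcal A}e^{-V/\varepsilon}\big],\qquad \log Z_0=\frac{|\mathbb T|}\pi\sum_{\gamma\ne0}\chi(\gamma)\frac{K_1(2|\gamma|)}{|\gamma|},$$
where $K_1$ is the modified Bessel function. The total mass $Z(\mathbb T)$ is invariant under isometries of the plane. We shall use the classical formula
$$\int_{\mathbb R}e^{ipa-t\sqrt{m^2+p^2}}\frac{dp}{2\pi}=\frac{mt}{\pi r}K_1(mr),\qquad r=\sqrt{t^2+a^2}.\tag{1.2}$$

**Proposition 1.1.** *Let $(\gamma,\gamma')$ be any basis of $\mathbb L$. Put $L=|\gamma|$ and $T=|\mathbb T|/L$, and let $a$ be the component of $\gamma'$ along $\gamma$. Then*
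$$Z(\mathbb T)=\operatorname{Tr}\big(\mathcal C^{(1-\chi(\gamma'))/2}\,\mathcal U(a)\,e^{-TH_L^{\chi(\gamma)}}\big).$$

*Proof.* This is the Feynman–Kac formula for traces [HK]. The operators $\mathcal C$ and $\mathcal U(a)$ act by orthogonal maps of the configuration space, so they only change the gluing condition of the paths. As usual, one first cuts off the spatial momenta in the interaction and then removes the cutoff by Nelson's estimate.

It remains to identify the free factor. Without the Casimir term, its logarithm is
$$\sum_{n\ge1}\frac{\chi(\gamma')^n}n\sum_qe^{inaq-nT\sqrt{q^2+4}},$$
where $q$ runs over the one-particle momenta. Poisson summation and (1.2) turn this into the part of $\log Z_0$ indexed by $\mathbb L\setminus\mathbb Z\gamma$. Expanding the logarithm in (1.1) gives the remaining part. $\square$

We call this representation the *channel* $\gamma$, with circle length $L$ and time $T$. For a rectangle with sides $a,b$ and twists $\alpha,\beta$ we write $Z_{\alpha\beta}(a,b)$. Thus
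$$Z_{\alpha\beta}(a,b)=\operatorname{Tr}\big(\mathcal C^{(1-\beta)/2}e^{-bH_a^\alpha}\big)=Z_{\beta\alpha}(b,a)>0.$$

### 1.3. Main results

**Theorem 1.2.** *Let $\sqrt3<\mu<2$. There are $c,\varepsilon_0>0$ such that, for each $\varepsilon\in(0,\varepsilon_0)$, there exist real numbers $\mathfrak e$, $M<M^*$ and $L_0$ with the following properties.*

1. *For $L\ge L_0$, the operator $H_L^+-\mathfrak eL$ has two eigenvalues of modulus at most $e^{-\mu L}$. The rest of its spectrum lies in $[\mu,\infty)$.*

2. *Let $\lambda_0(L,p)\le\lambda_1(L,p)\le\cdots$ be the eigenvalues of $H_L^--\mathfrak eL$ at momentum $p$, with multiplicity. Put*
$$E_0(p)=\sqrt{M^2+p^2},\qquad E_1(p)=\sqrt{M^{*2}+p^2},\qquad E_j(p)=+\infty\quad(j\ge2).$$
*Then, for all $L\ge L_0$, $p\in\frac\pi L\mathbb Z$ and $j\ge0$,*
$$\big|\min\{\lambda_j(L,p),M+\mu\}-\min\{E_j(p),M+\mu\}\big|\le e^{-cL^{1/8}}.\tag{1.3}$$

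3. *As $\varepsilon\to0$,*
$$M=\frac4{3\varepsilon}+\frac1{2\sqrt3}-\frac3\pi+o(1),\qquad M^*=M+\sqrt3+o(1).$$

The main statement is part 2. Part 1 fixes the zero of energy and is the periodic counterpart of the mass gap of [GJS]. Part 3 identifies the two shells with the states predicted in [DHN].

Mapping eigenvectors to the corresponding basis vectors gives the following statement on the dynamics.

**Corollary 1.3.** *Let $\mu'<\mu$, and let $L$ be large. There is an isometry $J$ from the spectral subspace $\{H_L^--\mathfrak eL\le M+\mu'\}$ into $\ell^2(\frac\pi L\mathbb Z)\otimes\mathbb C^2$ such that $JP=pJ$ and, for all $t\in\mathbb R$,*
$$\big\|Je^{-it(H_L^--\mathfrak eL)}-e^{-it\operatorname{diag}(E_0(p),E_1(p))}J\big\|\le|t|\,e^{-cL^{1/8}}.$$

**Remark 1.4.**

1. The parameter $\varepsilon$ stays fixed while $L\to\infty$. The relativistic dispersion relation is therefore exact, and no Ehrenfest time appears in Corollary 1.3.
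2. The kink-meson continuum is expected to start at $M+2+o(1)$, so the range of $\mu$ should be optimal. We prove nothing above $M+\mu$.
3. The infinite volume limit is taken at the level of energy-momentum spectra. We do not construct a limiting representation of the field algebra, and we do not compare it with the sectors of [Fr].

**Outline of the proof.** Let $D(r)$ be the splitting of the two lowest eigenvalues of $H_r^+$. The quantity $\operatorname{Tr}(\mathcal U(a)e^{-TH_L^-})$ is the partition function of a skew torus. In the channel $(a,T)$ it becomes a twisted trace in the periodic sector. After the vacuum energy is subtracted, it is close to $LTD(r)/r$, with $r=\sqrt{T^2+a^2}$. Integrating over $a$ shows that the trace at momentum zero is close to
$$F(T)=\frac12\int_{\mathbb R}\frac Tr\,D(r)\,da,$$
which does not depend on $L$.

Laplace's method shows that $F$ is nearly a sum of two exponentials when $T$ is of order $\log(1/\varepsilon)$. This forces two isolated eigenvalues on a suitable circle. These in turn determine $F$ at twice the time, and the argument repeats on a larger circle. Finally, inverting the transform gives $D$, and hence the trace at every momentum.

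**Conventions.** We put $\Lambda=\log(1/\varepsilon)$ and $T_*=\Lambda/100$, and we fix
$$\mu<\mu_1<\mu_2<\mu_3<\mu_4<\mu_5<2.$$
The parameter $\varepsilon$ is always assumed small enough. Except in Subsection 4.3, constants are independent of $\varepsilon$ and of all lengths. The symbol $\mathrm{poly}$ stands for a power $\Lambda^C$.

## 2. Semi-classical analysis in moderate volume

In this section all tori are rectangular. We write
$$\mathcal E(u)=\int\big(\tfrac12u'^2+U(u)\big)dx,\qquad\mathcal S(u)=\int_{\mathbb T}\big(\tfrac12|\nabla u|^2+U(u)\big).$$

### 2.1. The classical field equation

For large $L$, let $k=k_L$ be the solution of $k''=U'(k)$ that vanishes at $0$ and $L$ and is positive in between. It is antiperiodic, symmetric about $L/2$, and increasing on $[0,L/2]$. It satisfies $k'^2=(1-k^2)^2-\beta^2$, where $\beta=1-k(L/2)^2$.

The period integral gives $L\le C(1+\log(1/\beta))$, so $\beta\le Ce^{-cL}$. It follows that
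$$\int_0^Lk'^2=S+O(e^{-cL}),\qquad\mathcal E(k)=S+O(e^{-cL}).\tag{2.1}$$
Moreover $k\to\tanh$ locally uniformly, and $1-k^2\le k'+\beta$ on $[0,L/2]$. Hence the potential $W=U''(k)-4=6(k^2-1)$, restricted to $[-L/2,L/2]$, converges to $-6\operatorname{sech}^2$ in $L^1(\mathbb R)$.

**Lemma 2.1.** *If $u\in H_0^1(0,L)$, then $\delta=\mathcal E(u)-\mathcal E(k)\ge0$ and $\min_\pm\|u\mp k\|_\infty^2\le CL\delta$.*

*Proof.* We use the substitution $u=kw$ of [LM]. Since $k''/k=2(k^2-1)$,
$$2\delta=\int k^2w'^2+\int(u^2-k^2)^2.$$
Let $w_0=w(L/2)$. Changing the sign of $u$, we may assume $w_0\ge0$. As $k$ increases towards $L/2$, we have $|u-w_0k|\le\sqrt{L/2}\,\|kw'\|_2\le\sqrt{L\delta}$. Also $\|k(|u|-k)\|_2\le\sqrt{2\delta}$. Therefore
$$|w_0-1|\,\|k^2\|_2\le\sqrt{2\delta}+\|k\|_2\sqrt{L\delta},$$
which gives $|w_0-1|\le C\sqrt{L\delta}$. $\square$

Consider a torus with large sides $L$ and $T$, in the variables $x$ and $y$, and periodic in $y$. If it is periodic in $x$, put $\mathcal M=\{\pm1\}$ and $\mathcal S_{\min}=0$. If it is antiperiodic in $x$, put $\mathcal M=\{k(\cdot-b):b\in\mathbb R/2L\mathbb Z\}$ and $\mathcal S_{\min}=T\mathcal E(k)$.

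**Lemma 2.2.** *In both cases, $\operatorname{dist}_{H^1}(u,\mathcal M)^2\le(L+T)^C\big(\mathcal S(u)-\mathcal S_{\min}\big)$.*

*Proof.* Let $\delta=\mathcal S(u)-\mathcal S_{\min}$. We first find $u_0\in\mathcal M$ with $\|u-u_0\|_2^2\le(L+T)^C\delta$.

In the periodic case this follows from Poincaré's inequality and $\||u|-1\|_2^2\le2\delta$. In the antiperiodic case each line $y=\text{const}$ contains a zero of $u$, so its energy is at least $\mathcal E(k)$. On some line the excess energy is at most $\delta$. We apply Lemma 2.1 on that line and use $\|\partial_yu\|_2^2\le2\delta$.

Finally, $u_0$ is a critical point and $U''\ge-2$. Hence $\delta\ge\frac12\|\nabla(u-u_0)\|_2^2-\|u-u_0\|_2^2$. $\square$

**Lemma 2.3.** *Let $r$ be large and $\ell=r^3$. Let $u$ be a smooth function on the periodic torus $[0,4\ell]\times[0,r]$, and let $\bar u_j$ be its mean over the block $[(j-1)\ell,j\ell]\times[0,r]$. If $\min(\bar u_1,\bar u_2)\le\frac14$ and $\max(\bar u_1,\bar u_2)\ge-\frac14$, then*
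$$\mathcal S(u)\ge(2S-Ce^{-c\ell})\,r.$$

*Proof.* We may assume $\mathcal S(u)\le3r$. On any line $y=\text{const}$, the block means then differ from the $\bar u_j$ by at most $\sqrt{r/\ell}\,\|\partial_yu\|_2\le\frac14$. So one block has mean at least $-\frac12$ on that line, and one has mean at most $\frac12$. It suffices to show that the line has energy at least $2S-Ce^{-c\ell}$. Since $2S<3$, we may assume that its energy is at most $3$.

An interval $I$ at whose ends $u$ vanishes carries energy at least $c\min(1,|I|)$. Indeed, either $|u|\le\frac12$ on $I$, or $\int_I|u'||1-u^2|\ge c$.

Suppose that all components of $\{u>0\}$ are shorter than $\vartheta\ell$. Then $|\{u\ge0\}|\le C(1+\vartheta\ell)$. Since also $\int||u|-1|\le C\sqrt\ell$, every block mean is at most $-1+C\vartheta+C\ell^{-1/2}$. This is impossible for a small fixed $\vartheta$.

So there is a positive component of length at least $\vartheta\ell$, and by symmetry a negative one. Lemma 2.1 and (2.1) apply to each of them. $\square$

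### 2.2. The quadratic fluctuations

Let $\Omega_j^2$ and $\omega_j^2$, $j\ge0$, be the increasing eigenvalues of $h=-\partial_x^2+4+W$ and of $-\partial_x^2+4$ on antiperiodic functions. Since $k$ is a minimizer and $hk'=0$, we have $h\ge0$ and $\Omega_0=0$. Also $|\Omega_j^2-\omega_j^2|\le6$.

Let $\overline W$ be the mean of $W$. For fixed $L$ one has the classical asymptotics $\Omega_j^2=\omega_j^2+\overline W+O(1/j)$ [Ea]. We use it only to justify the convergence and rearrangement of series. Define
$$m_L=\frac12\sum_j\Big(\Omega_j-\omega_j-\frac{\overline W}{2\omega_j}\Big).$$

**Lemma 2.4.** *As $L\to\infty$, we have $\Omega_1\to\sqrt3$, $\liminf\Omega_2\ge2$ and $m_L\to\frac1{2\sqrt3}-\frac3\pi$.*

*Proof.* For $\kappa>0$ let $B_L(\kappa)=|W|^{1/2}(-\partial_x^2+\kappa^2)^{-1}|W|^{1/2}$. The resolvent kernel is $\sum_n(-1)^ne^{-\kappa|x-x'+nL|}/2\kappa$, and $W$ converges in $L^1$. Hence $B_L(\kappa)$ converges in Hilbert–Schmidt norm to the corresponding operator $B(\kappa)$ on the line. The Birman–Schwinger principle gives the first two claims.

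Now let $\kappa^2=4+\nu^2$. The identity $\int_0^\infty\log\frac{\nu^2+\Omega^2}{\nu^2+\omega^2}d\nu=\pi(\Omega-\omega)$ shows that
$$m_L=\frac1{2\pi}\int_0^\infty\log{\det}_2\big(1-B_L(\kappa)\big)\,d\nu .$$
From $h\ge0$ and $W\ge-6$ we get $B_L\le6/(6+\nu^2)$. We also have $\|B_L\|_{HS}\le C/\kappa$. So dominated convergence applies.

On the line, $\operatorname{Tr}B=6/\kappa$, and $\det(1-B)$ is the Jost function $\frac{(\kappa-1)(\kappa-2)}{(\kappa+1)(\kappa+2)}$. Integration by parts gives
$$\int_0^\infty\Big(\log\frac{(\kappa-1)(\kappa-2)}{(\kappa+1)(\kappa+2)}+\frac6\kappa\Big)d\nu=-6+6\int_0^\infty\frac{d\nu}{\kappa(\kappa^2-1)}=-6+\frac\pi{\sqrt3}.\qquad\square$$

### 2.3. A large deviation bound

Let $\mathbb T$ have sides at least $1$ and area at most $1/\varepsilon$. Put $\mathcal L_0=-\Delta+4$ and $N=\varepsilon^{-300}$. Let $\Pi$ be the projection on the Fourier modes $|q|\le N$, and let $\mathcal X_N$ be its real range. Define $V_N$ and $Z_N$ by replacing $\phi$ with $\Pi\phi$ in the interaction, with Wick constant $\varepsilon c_N$, where
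$$c_N=\varepsilon^{-1}\mathbb E(\Pi\phi(0))^2-\sum_{\gamma\ne0}\chi(\gamma)G(\gamma)=O(\Lambda).$$

We recall Nelson's argument [Si], keeping track of the parameters. For $N'\ge N$,
$$V_{N'}\ge-C|\mathbb T|\log^2N',\qquad\|V-V_{N'}\|_{L^2}\le C|\mathbb T|^{1/2}N'^{-1/2}.$$
Hypercontractivity then gives $\mathbb P(|V-V_{N'}|>\varepsilon^2)\le e^{-2N'^{1/5}}$. We decompose according to the first $N'=2^jN$ for which $|V-V_{N'}|\le\varepsilon^2$. This yields, uniformly in the event $\mathcal A$,
$$Z(\mathcal A)=(1+O(\varepsilon))Z_N(\mathcal A)+O(e^{-\varepsilon^{-3}}).\tag{2.2}$$

Under $Z_N$, the modes above $N$ are free, and $\Pi\phi$ has weight $Z_0\det(\Pi\mathcal L_0/2\pi\varepsilon)^{1/2}e^{-\mathcal S_N(u)/\varepsilon}du$ on $\mathcal X_N$. Here
$$\mathcal S_N(u)=\mathcal S(u)-3\varepsilon c_N\int(u^2-1)+\tfrac32\varepsilon^2c_N^2|\mathbb T|.\tag{2.3}$$

**Lemma 2.5.** *There is a centred Gaussian field $\zeta$, with covariance at most $8\mathcal L_0^{-1}$, such that for every event $\mathcal A$*
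$$Z(\mathcal A)\le e^{C|\mathbb T|\Lambda}\Big(e^{-|\mathbb T|/\varepsilon}+\sup_{u\in\mathcal X_N}e^{-\mathcal S(u)/\varepsilon}\,\mathbb P(u+\sqrt\varepsilon\,\zeta\in\mathcal A)\Big).$$

*Proof.* The potential in $\mathcal S_N$ has second derivative at least $-3$. Fix the component $v$ of the field on the modes $|q|\le2$. Then $\mathcal S_N$ is strictly convex in the other modes. If $u(v)$ is its minimizer, every $w$ supported on $2<|q|\le N$ satisfies
$$\mathcal S_N(u(v)+w)\ge\mathcal S_N(u(v))+\tfrac12\langle w,(-\Delta-3)w\rangle.$$

Let $\zeta$ have covariance $0$ on $|q|\le2$, covariance $(-\Delta-3)^{-1}$ on $2<|q|\le N$, and covariance $\mathcal L_0^{-1}$ above $N$. The change of normalization costs $\prod_{2<|q|\le N}\big(\frac{q^2+4}{q^2-3}\big)^{1/2}\le e^{C|\mathbb T|\Lambda}$. There are $O(|\mathbb T|)$ low modes. Hence
$$Z_N(\mathcal A)\le e^{C|\mathbb T|\Lambda}\int e^{-\mathcal S_N(u(v))/\varepsilon}\,\mathbb P(u(v)+\sqrt\varepsilon\,\zeta\in\mathcal A)\,dv.$$
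By (2.3) and $U(s)\ge s^2-\frac32$,
$$\varepsilon^{-1}\mathcal S_N(u)\ge(\varepsilon^{-1}-C\Lambda)\mathcal S(u)-C|\mathbb T|\Lambda\ge\varepsilon^{-1}\min(\mathcal S(u),|\mathbb T|)+\|u\|_2^2-C'|\mathbb T|\Lambda.$$
We integrate over $v$, using $\|u(v)\|_2\ge\|v\|_2$, and apply (2.2). $\square$

### 2.4. Laplace asymptotics

**Proposition 2.6.** *Let $T_*\le T\le6T_*$.*

*(a) If $T_*\le L\le6T_*$, then $Z_{++}(L,T)=2+O(\Lambda^2e^{-2\min(L,T)})$.*

*(b) If $T_*\le L\le\Lambda^{20}$, then $Z_{-+}(L,T)\le e^{-1.3\,T/\varepsilon}$.*

*(c) If $L=T_*^7$, then*
$$Z_{-+}(L,T)=L\sqrt{\frac{2S}{\pi\varepsilon T}}\;e^{-T(S/\varepsilon+m_L)}\big(1+e^{-T\Omega_1}+O(e^{-\mu_5T})\big).$$

*Proof.* Part (b) follows from Lemma 2.5, the bound $\mathcal S\ge T\mathcal E(k)$ and (2.1). For (a) and (c), note that $\varepsilon^{1/3}\le e^{-2T}$ and $Z_0=1+O(|\mathbb T|e^{-2\min(L,T)})$. All derivatives of $k$ are bounded uniformly in $L$, so $\|k-\Pi k\|_{C^3}\le\varepsilon^{10}$.

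*Step 1: localization.* Let $\rho=\varepsilon^{9/20}$, and let $\mathcal A$ be the event $\operatorname{dist}_\infty(\Pi\phi,\Pi\mathcal M)>\rho$. On $\mathcal X_N$ we have $\|\cdot\|_\infty\le C\sqrt\Lambda\|\cdot\|_{H^1}$. By Lemma 2.2, any $u\in\mathcal X_N$ at distance more than $\rho/2$ from $\Pi\mathcal M$ satisfies $\mathcal S(u)\ge\mathcal S_{\min}+\rho^2/\mathrm{poly}$.

Next, let $\zeta$ be a centred Gaussian field in $\mathcal X_N$ with covariance at most $\mathrm{poly}\cdot\mathcal L_0^{-1}$. Its pointwise variance is at most $\mathrm{poly}$. Bernstein's inequality and a union bound on a grid of mesh $c/N$ give
$$\mathbb P(\sqrt\varepsilon\|\zeta\|_\infty\ge\rho/2)\le\exp(-\varepsilon^{-1/10}/\mathrm{poly}).\tag{2.4}$$
Lemma 2.5 therefore yields $Z(\mathcal A)\le\exp(-\mathcal S_{\min}/\varepsilon-\varepsilon^{-1/11})$, which is negligible. By (2.2), it remains to compute $Z_N(\mathcal A^c)$.

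*Step 2: the periodic case.* For $\|v\|_\infty\le\rho$ we have $\mathcal S_N(\pm1+v)=\frac12\langle v,\mathcal L_0v\rangle+O(\varepsilon^{4/3})$. With (2.4), this gives $Z_N(\mathcal A^c)=2Z_0(1+O(\varepsilon^{1/3}))$, and (a) follows.

*Step 3: the translation mode.* In the antiperiodic case, $\Pi\mathcal M$ is a closed curve in $\mathcal X_N$ of length $2L\|\Pi k'\|_{L^2(\mathbb T)}$. Its curvature is bounded, and $\|k(\cdot-b)-k\|_2\ge c\min(1,|b|)$ for $|b|\le L$. So normal coordinates are valid in an $L^2$ tube of fixed radius.

By translation invariance we may write the field as $\Pi k+v$, with $v\in\mathcal X_N$ orthogonal to $\mathsf n=k'/\|k'\|_{L^2(\mathbb T)}$. The set $\mathcal A^c$ contains $\{\|v\|_\infty\le\rho\}$ and is contained in $\{\|v\|_\infty\le\mathrm{poly}\cdot\rho\}$. On the larger set the Jacobian is $1+O(\varepsilon^{1/3})$, and
$$\mathcal S_N(\Pi k+v)=T\mathcal E(k)-\frac{\varepsilon c_N}2\int_{\mathbb T}W+\frac12\langle v,\mathcal Lv\rangle+O(\varepsilon^{4/3}),\qquad\mathcal L=-\partial_y^2+h.$$
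By Lemma 2.4, $\mathcal L\ge cT^{-2}$ on $\mathsf n^\perp$. Hence $\widetilde{\mathcal L}=\mathcal L+|\mathsf n\rangle\langle\mathsf n|$ satisfies $\widetilde{\mathcal L}\ge\mathcal L_0/\mathrm{poly}$. By (2.4), the Gaussian integral may be extended to all of $\mathcal X_N\cap\mathsf n^\perp$.

The vector $\Pi\mathsf n$ is an eigenvector of $\Pi\widetilde{\mathcal L}\Pi$ with eigenvalue $1$, up to $O(\varepsilon^9)$. So the determinant on that hyperplane equals $\det\Pi\widetilde{\mathcal L}\Pi$, up to a factor $1+O(\varepsilon)$. Using (2.1), we obtain
$$Z_N(\mathcal A^c)=(1+O(\varepsilon^{1/3}))\,Z_0\,2L\sqrt{\frac{ST}{2\pi\varepsilon}}\;e^{-ST/\varepsilon}\,\mathcal D_N^{-1/2},\qquad\mathcal D_N=\frac{\det\Pi\widetilde{\mathcal L}\Pi}{\det\Pi\mathcal L_0\Pi}\,e^{-c_N\int_{\mathbb T}W}.$$

*Step 4: the determinant.* Let $X=\mathcal L_0^{-1/2}(W+|\mathsf n\rangle\langle\mathsf n|)\mathcal L_0^{-1/2}$. Then
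$$1+X\ge1/\mathrm{poly},\qquad\|X\|_{HS}\le\mathrm{poly},\qquad\|X-\Pi X\Pi\|_{HS}\le\mathrm{poly}\cdot N^{-1/2}.$$
Thus $\det_2(1+\Pi X\Pi)=(1+O(\varepsilon))\det_2(1+X)$. Moreover $\operatorname{Tr}(\Pi W\mathcal L_0^{-1})=(c_N+O(e^{-2T}))\int_{\mathbb T}W$.

Decomposing in the frequencies $\nu\in\frac{2\pi}T\mathbb Z$ of the variable $y$, we find that $\mathcal D_N$ equals
$$\prod_\nu\prod_j\frac{\nu^2+\Omega_j^2}{\nu^2+\omega_j^2}\exp\Big(-\frac{\overline W}{\nu^2+\omega_j^2}\Big)$$
up to a factor $1+O(\mathrm{poly}\cdot e^{-2T})$. Here the single vanishing numerator is replaced by $1$. We now use
$$\prod_\nu\frac{\nu^2+\Omega^2}{\nu^2+\omega^2}=\frac{\sinh^2(T\Omega/2)}{\sinh^2(T\omega/2)},\qquad\sum_\nu\frac1{\nu^2+\omega^2}=\frac T{2\omega}\coth\frac{T\omega}2 .$$
For the zero mode, $2\sinh(T\Omega_0/2)$ is replaced by $T$. Since $\omega_j\ge2$, the result is
$$\mathcal D_N^{-1/2}=\frac{e^{-Tm_L}}T\prod_{j\ge1}(1-e^{-T\Omega_j})^{-1}\big(1+O(\mathrm{poly}\cdot e^{-2T})\big).$$
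By Lemma 2.4 and $\Omega_j^2\ge\omega_j^2-6$, the product is $1+e^{-T\Omega_1}+O(e^{-\mu_5T})$. This proves (c). $\square$

## 3. The periodic sector

### 3.1. A uniform gap above the two vacua

Even and odd refer to the eigenspaces of $\mathcal C$. We write $\operatorname{Tr}'$ for the trace over the orthogonal complement of the lowest even and lowest odd eigenvectors.

**Proposition 3.1.** *There is $\mathfrak e$, with $|\mathfrak e|\le e^{-\mu_5T_*}$, such that the following holds for every $r\ge T_*$. The lowest even and odd eigenvalues $\lambda_\pm(r)$ of $H_r^+-\mathfrak er$ satisfy $|\lambda_\pm(r)|\le Ce^{-\mu_5r}$, and*
$$\operatorname{Tr}'e^{-\tau(H_r^+-\mathfrak er)}\le(Ce^{-\mu_5r})^{\tau/r}\qquad(\tau\ge r).$$

*Proof.* Say that $(a,b)$ is *$(\mathfrak f,\eta)$-good* if
$$|e^{\mathfrak fab}Z_{++}(a,b)-2|\le\eta,\qquad e^{\mathfrak fab}Z_{-+}(a,b)\le\eta,\qquad e^{\mathfrak fab}Z_{+-}(a,b)\le\eta.$$
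This property is symmetric in $a$ and $b$.

Suppose that $(a,R)$ and $(a,2R)$ are $(\mathfrak f,\eta)$-good, with $\eta$ small. The even and odd traces of $e^{-b(H_a^+-\mathfrak fa)}$ are $\frac12e^{\mathfrak fab}(Z_{++}\pm Z_{+-})$. For $b=R$ and $b=2R$ they equal $1+O(\eta)$. Let $\epsilon_\pm(a)$ be the lowest even and odd eigenvalues of $H_a^+-\mathfrak fa$. Lemma A.1 gives
$$R|\epsilon_\pm(a)|\le C\eta,\qquad\operatorname{Tr}'e^{-R(H_a^+-\mathfrak fa)}\le C\eta.\tag{3.1}$$
Consequently, for $R\le b\le4R$,
$$e^{\mathfrak fab}Z_{+\pm}(a,b)=e^{-b\epsilon_+(a)}\pm e^{-b\epsilon_-(a)}+O(\eta^{b/R}),\qquad e^{\mathfrak fab}Z_{-+}(a,b)\le\eta^{b/R}.\tag{3.2}$$

Now assume that all of $[R,2R]^2$ is $(\mathfrak f,\eta)$-good. By (3.2) and symmetry, $[R,4R]\times[R,2R]$ is $(\mathfrak f,C\eta)$-good. So (3.1) and (3.2) hold for all $a\in[R,4R]$, with $C\eta$ in place of $\eta$.

On $[2R,4R]^2$ we obtain $e^{\mathfrak fab}Z_{-+}\le C\eta^2$. By symmetry the same bound holds for $Z_{+-}$. Then (3.2) gives $R|\epsilon_+(a)-\epsilon_-(a)|\le C\eta^2$, and so
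$$e^{\mathfrak fab}Z_{++}(a,b)=2e^{-b\epsilon_+(a)}(1+O(\eta^2)).$$
The symmetry of $Z_{++}$ now shows that $b\epsilon_+(a)=a\epsilon_+(b)+O(\eta^2)$. Take $b=2R$ in this relation, and put $\mathfrak f'=\mathfrak f+\epsilon_+(2R)/2R$. We conclude that $[2R,4R]^2$ is $(\mathfrak f',C\eta^2)$-good, and that $|\mathfrak f'-\mathfrak f|\le C\eta/R^2$.

By Proposition 2.6 (a) and (b), the iteration can start at any $R\in[T_*,2T_*]$, with $\mathfrak f=0$ and $C\eta\le e^{-\mu_5R}$. The last inequality is preserved when $R$ is doubled. The numbers $\mathfrak f$ converge to $\mathfrak e=\lim_{a\to\infty}a^{-1}\inf\operatorname{spec}H_a^+$, which does not depend on the starting point. Hence $[r,2r]^2$ is $(\mathfrak e,Ce^{-\mu_5r})$-good for every $r\ge T_*$, and (3.1) concludes the proof. $\square$

This proves part 1 of Theorem 1.2. From now on we write
$$\widetilde H_L^\pm=H_L^\pm-\mathfrak eL,\qquad D(r)=\lambda_-(r)-\lambda_+(r).$$
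Since $Z_{+-}(r,\tau)>0$ for all $\tau$, we have $D(r)\ge0$. The function $D$ is measurable, being a pointwise limit of continuous functions. Each of the two lowest eigenvalues is simple in its sector, and spatial reflection reverses $P$. The two eigenvectors therefore have momentum zero.

### 3.2. Twisted traces

The splitting $D(r)$ is of size roughly $e^{-Sr/\varepsilon}$. To see it in a trace at moderate times, we must show that the even and odd excited states cancel to the same precision.

**Proposition 3.2.** *For $r\ge T_*$, $r^6\le\tau\le r^{21}$ and $b\in\mathbb R$,*
$$\operatorname{Tr}\big(\mathcal C\,\mathcal U(b)e^{-\tau\widetilde H_r^+}\big)=\tau D(r)\big(1+O(e^{-\mu_4r})\big)+O\big(e^{-(S/\varepsilon+10)r}\big).$$

*Proof.* The two lowest states contribute $e^{-\tau\lambda_+}-e^{-\tau\lambda_-}$. By Proposition 3.1, this is the first term. Let $\mathcal R$ be the contribution of the other states.

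If $r\ge\varepsilon^{-1/5}$, then $\tau\ge r/\varepsilon$ and $|\mathcal R|\le e^{-\mu\tau}\le e^{-\mu r/\varepsilon}$. This suffices, because $\mu>S$.

Suppose now that $r<\varepsilon^{-1/5}$. Put $\ell=r^3$ and $Q=e^{-\ell\widetilde H_r^+}$. In the Feynman–Kac representation of $Q$, insert the sign of the mean of $\phi$ over the slab of thickness $\ell$. This defines a self-adjoint operator $\Sigma$, which commutes with $\mathcal U(b)$ and anticommutes with $\mathcal C$. Traces of words in $Q$ and $\Sigma$ are torus integrals with the corresponding signs $\sigma_j$ inserted. In particular $\|\Sigma\|_{HS}\le\|Q\|_{HS}\le3$.

On the torus of Lemma 2.3, the numbers $\|[Q,\Sigma]\|_{HS}^2$ and $\|\Sigma^2-Q^2\|_{HS}^2$ are the integrals of
$$(\sigma_1-\sigma_2)(\sigma_4-\sigma_3)\qquad\text{and}\qquad(\sigma_1\sigma_2-1)(\sigma_3\sigma_4-1).$$
Both are at most $4e^{\mathfrak e|\mathbb T|}Z(\sigma_1\ne\sigma_2)$.

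We estimate this by Lemma 2.5. If $u$ satisfies the hypothesis of Lemma 2.3, its action is at least $(2S-Ce^{-c\ell})r$, and $re^{-c\ell}/\varepsilon\le1$. Otherwise, the event $\sigma_1\ne\sigma_2$ requires a block mean of $\sqrt\varepsilon\,\zeta$ to exceed $\frac14$ in modulus. Such a mean has variance at most $2\varepsilon/(\ell r)$, so the probability is at most $4e^{-\ell r/(64\varepsilon)}$. Since $\Lambda\le100r$, we obtain
$$\|[Q,\Sigma]\|_{HS}+\|\Sigma^2-Q^2\|_{HS}\le e^{Cr^5-Sr/\varepsilon}.\tag{3.3}$$

The operator $Q$ has two eigenvalues in $[\frac12,2]$. The others are at most $e^{-\ell}$, and their sum is at most $1$. Define $f$ on the spectrum of $Q$ by $f=0$ on the two largest eigenvalues, and $f(s)=s^{\tau/\ell-2}$ elsewhere. Then $\|f(Q)\|_{HS}$ and the Lipschitz constant of $f$ are at most $e^{-\tau/2}$. Taking matrix elements in an eigenbasis of $Q$ gives
$$\|[f(Q),\Sigma]\|_{HS}\le e^{-\tau/2}\|[Q,\Sigma]\|_{HS}.$$

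Let $Y=\mathcal C\,\mathcal U(b)$. This unitary commutes with $Q$ and anticommutes with $\Sigma$. By cyclicity, $\operatorname{Tr}(Y\Sigma f(Q)\Sigma)=-\operatorname{Tr}(Yf(Q)\Sigma^2)$. Therefore
$$\mathcal R=\operatorname{Tr}\big(Yf(Q)Q^2\big)=\tfrac12\operatorname{Tr}\big(Y[f(Q),\Sigma]\Sigma\big)+\operatorname{Tr}\big(Yf(Q)(Q^2-\Sigma^2)\big).$$
By (3.3), $|\mathcal R|\le C\exp(-\tau/2+Cr^5-Sr/\varepsilon)$. This is enough, since $\tau\ge r^6$. $\square$

Reading a rectangle in its two channels, we obtain
$$\operatorname{Tr}e^{-r\widetilde H_L^-}=LD(r)\big(1+O(e^{-\mu_4r})\big)+O\big(e^{-(S/\varepsilon+10)r}\big),\qquad r^6\le L\le r^{21}.\tag{3.4}$$

### 3.3. A rough bound at all scales

**Lemma 3.3.** *For $\tau\ge T_*$ and $T_*\le L\le\tau^{20}$,*
$$\operatorname{Tr}e^{-\tau\widetilde H_L^-}\le e^{-\tau/\varepsilon},\qquad D(\tau)\le e^{-\tau/\varepsilon}.$$

*Proof.* Let $y(\tau)$ be the supremum of the trace over this range of $L$. For $L\le\tau^{20}$, the trace at time $2\tau$ is at most $y(\tau)^2$. For $\tau^{20}<L\le(2\tau)^{20}$, we compare with the length $\tau^{20}$ by means of (3.4). Altogether,
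$$y(2\tau)\le C\big(y(\tau)^2+e^{-2S\tau/\varepsilon}\big).$$
Hence $\tilde y(\tau)=(C+1)(y(\tau)+e^{-S\tau/\varepsilon})$ satisfies $\tilde y(2\tau)\le\tilde y(\tau)^2$.

By Proposition 2.6 (b), $\tilde y(\tau)\le e^{-1.2\,\tau/\varepsilon}$ on $[T_*,2T_*]$. The same bound therefore holds for all $\tau\ge T_*$. The bound on $D$ follows from (3.4). $\square$

## 4. The kink sector

### 4.1. The trace at fixed momentum

Let $\operatorname{Tr}_p$ be the trace over the subspace $\{P=p\}$. For $T\ge T_*$ define
$$F_p(T)=\frac12\int_{\mathbb R}e^{-ipa}\,\frac Tr\,D(r)\,da,\qquad r=\sqrt{T^2+a^2},$$
and put $F=F_0$.

**Proposition 4.1.** *For $T\ge T_*$, $T^7\le L\le T^{14}$ and $p\in\frac\pi L\mathbb Z$,*
$$\operatorname{Tr}_pe^{-T\widetilde H_L^-}=F_p(T)+O\big(e^{-\mu_4T}F(T)+e^{-(S/\varepsilon+10)T}\big).$$

*Proof.* The left-hand side is
$$\frac1{2L}\int_{-L}^Le^{-ipa}z(a)\,da,\qquad z(a)=\operatorname{Tr}\big(\mathcal U(a)e^{-T\widetilde H_L^-}\big).$$
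By Proposition 1.1, $z(a)=e^{\mathfrak eLT}Z(\mathbb T)$. Here $\mathbb T$ is generated by $\gamma_1=(L,0)$ and $\gamma_2=(a,T)$, with $\chi(\gamma_1)=-1$ and $\chi(\gamma_2)=1$. The factor $e^{\mathfrak eLT}$ depends only on the area, so it replaces $H$ by $\widetilde H$ in every channel.

*Case $|a|\le2T$.* In the channel $\gamma_2$ the circle is periodic of length $r$, the time is $LT/r$, and $\mathcal C$ is inserted. Proposition 3.2 gives
$$z(a)=\frac{LT}rD(r)\big(1+O(e^{-\mu_4T})\big)+O\big(e^{-(S/\varepsilon+10)T}\big).$$

*Case $2T<|a|\le L$.* All nonzero lattice vectors have length at least $T$. Choose a reduced basis $(\gamma,\gamma')$, so that $|\gamma|\le|\gamma'|$ and $\frac{\sqrt3}2|\gamma||\gamma'|\le LT$.

If $\chi(\gamma)=-1$, we use the channel $\gamma$. Its circle is antiperiodic, of length at most $L$. Its time is at least $\frac12\sqrt{LT}\ge2T$.

If $\chi(\gamma)=1$, then $\chi(\gamma')=-1$. Moreover $\gamma=j\gamma_1+n\gamma_2$ with $j$ even, and $n$ is odd because $\gamma$ is primitive. If $|n|\ge3$, then $|\gamma|\ge3T$. If $|n|=1$, then $|\gamma|\ge|jL\pm a|\ge|a|>2T$. We use the channel $\gamma'$. Its circle is antiperiodic, of length at most $L$. Its time is at least $\frac{\sqrt3}2|\gamma|\ge\sqrt3\,T$.

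In both situations $z(a)$ is the trace of an antiperiodic semigroup multiplied by a unitary. Lemma 3.3 gives $z(a)\le e^{-\sqrt3\,T/\varepsilon}$. The same lemma bounds the part $|a|>2T$ of the integral defining $F_p(T)$ by $e^{-2T/\varepsilon}$. Since $\sqrt3>S$, both terms are absorbed in the error. $\square$

### 4.2. Induction on scales

**Proposition 4.2.** *There are $M$ and $M^*$, satisfying part 3 of Theorem 1.2, such that*
$$F(t)=e^{-tM}+e^{-tM^*}+O\big(te^{-t(M+\mu_3)}\big)\qquad(t\ge T_*).$$

*Proof.* Let $T_n=2^nT_*$. We construct $A_n$, $A_n^*$ and $\theta_n$ such that
$$\big|F(t)-e^{-tA_n}-e^{-tA_n^*}\big|\le e^{-t(A_n+\theta_n)}\qquad(T_n\le t\le3T_n),\tag{4.1}$$
$$A_n\le S/\varepsilon+2,\qquad1\le A_n^*-A_n\le\mu,\qquad\mu_3\le\theta_n\le\mu_4.\tag{4.2}$$

*The first scale.* Take $L=T_*^7$, and set $A_0=S/\varepsilon+m_L-\mathfrak eL$ and $A_0^*=A_0+\Omega_1$. Note that $\mathfrak eL\to0$ as $\varepsilon\to0$. Proposition 2.6 (c) and (3.4) give
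$$D(r)=\sqrt{\frac{2S}{\pi\varepsilon r}}\Big(e^{-rA_0}+e^{-rA_0^*}+O\big(e^{-r(A_0+\mu_4)}\big)\Big)\qquad(T_*\le r\le6T_*).$$

Let $t\in[T_*,3T_*]$. By Lemma 3.3, the region $r>6T_*$ contributes at most $e^{-5T_*/\varepsilon}$ to $F(t)$, which is negligible. For $A=S/\varepsilon+O(1)$, the one-dimensional Laplace method gives
$$\frac12\int_{r\le6T_*}\frac tr\sqrt{\frac{2S}{\pi\varepsilon r}}\,e^{-rA}\,da=e^{-tA}(1+O(\varepsilon)).$$
Thus (4.1) holds for $n=0$, with $\theta_0=\mu_4-C/T_*$. Lemma 2.4 gives (4.2).

*The inductive step.* Take $L=T_n^8$, and write $\lambda_i=\lambda_i(L,0)$. Proposition 4.1 applies with this single $L$ for all $t\in[T_n,6T_n]$. Together with (4.1), it shows that the hypothesis of Lemma A.2 holds with
$$T=T_n,\qquad E=A_n,\qquad E^*=A_n^*,\qquad\Theta=A_n+\theta_n-C/T_n.$$
Part (b) of that lemma gives
$$|\lambda_0-A_n|\le Ce^{-3T_n},\qquad|\lambda_1-A_n^*|\le Ce^{-T_n(A_n+\mu_3-A_n^*)},\tag{4.3}$$
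$$\sum_{i\ge2}e^{-T_n\lambda_i}\le Ce^{-T_n(A_n+\theta_n)}.$$
Raise the last inequality to the power $t/T_n$, and apply Proposition 4.1 again. We get
$$\big|F(t)-e^{-t\lambda_0}-e^{-t\lambda_1}\big|\le Ce^{-t(\lambda_0+\theta_n)}\qquad(T_n\le t\le6T_n).\tag{4.4}$$
This is (4.1) at the next scale, with $A_{n+1}=\lambda_0$, $A_{n+1}^*=\lambda_1$ and $\theta_{n+1}=\theta_n-C/T_n$.

The constants do not depend on $n$. The total change of $\theta_n$ is $O(1/T_*)$. By (4.3), the total change of $A_n$ and $A_n^*$ is $O(e^{-(\mu_3-\mu)T_*})$. Hence (4.2) persists for all $n$.

*The limit.* Let $M=\lim A_n$ and $M^*=\lim A_n^*$. They differ from $A_0$ and $A_0^*$ by $o(1)$, so Lemma 2.4 gives part 3 of Theorem 1.2.

Summing (4.3) first shows that $A_n$ and $A_n^*$ lie within $1/T_n$ of their limits. Summing it again then gives
$$|A_n-M|\le Ce^{-3T_n},\qquad|A_n^*-M^*|\le Ce^{-T_n(M+\mu_3-M^*)}.$$
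For $t\in[T_n,T_{n+1}]$, insert these bounds with index $n+1$ into (4.4). $\square$

### 4.3. End of the proof

We now fix $\varepsilon$, and constants may depend on it. Put
$$D_0(r)=\frac2\pi\big(MK_1(Mr)+M^*K_1(M^*r)\big).$$
By (1.2) and Fourier inversion, replacing $D$ with $D_0$ in the definition of $F_p(t)$ gives exactly $e^{-tE_0(p)}+e^{-tE_1(p)}$.

**Lemma 4.3.** *As $s\to\infty$, $D(s)=D_0(s)+O(e^{-(M+\mu_2)s})$.*

*Proof.* We have $F(t)=\int_t^\infty tD(r)(r^2-t^2)^{-1/2}dr$. By Fubini's theorem,
$$\int_s^\infty\frac{F(t)}{\sqrt{t^2-s^2}}\,dt=\frac\pi2\int_s^\infty D(r)\,dr,$$
and the same identity holds for $D_0$. Proposition 4.2 therefore gives
$$\int_s^\infty(D-D_0)=O\big(se^{-(M+\mu_3)s}\big).\tag{4.5}$$
In particular $\int_s^\infty D=O(e^{-Ms})$.

To differentiate (4.5), take $L=s^7$ and $g(t)=L^{-1}\operatorname{Tr}e^{-t\widetilde H_L^-}$. By (3.4) and (4.5), the primitive $\Phi(t)=\int_s^t(g-D_0)$ is $O(se^{-(M+\mu_3)s})$ on $[s,s+1]$.

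Lemma 3.3 shows that $\widetilde H_L^-\ge0$. Hence, on the same interval and for every $j\ge0$,
$$|g^{(j)}(t)|\le C_j\,g(s-1)\le C_j\int_{s-2}^{s-1}g=O(e^{-Ms}).$$
The derivatives of $D_0$ obey the same bound. We apply the interpolation inequality
$$\|\Phi'\|_\infty\le C_j\big(\|\Phi\|_\infty+\|\Phi\|_\infty^{1-1/j}\|\Phi^{(j)}\|_\infty^{1/j}\big),$$
with $j$ so large that $(1-1/j)\mu_3>\mu_2$. This gives $g(s)-D_0(s)=O(e^{-(M+\mu_2)s})$. A last use of (3.4) replaces $g(s)$ by $D(s)$. $\square$

*Proof of part 2 of Theorem 1.2.* Let $L$ be large, and put $T=L^{1/8}$ and $\Theta=M+\mu_1$. Write $\lambda_i=\lambda_i(L,p)$ and $E_j=E_j(p)$. Proposition 4.1 and Lemma 4.3 give, uniformly in $p$,
$$\Big|\sum_ie^{-t\lambda_i}-e^{-tE_0}-e^{-tE_1}\Big|\le e^{-t\Theta}\qquad(t=T,2T,3T).$$
Let $\delta=(\mu_1-\mu)/2$. There are three cases.

Suppose that $E_0\ge M+\mu+\delta$. Then $e^{-T\lambda_0}\le3e^{-T(M+\mu+\delta)}$. All the $\lambda_i$ exceed $M+\mu$, and the left-hand side of (1.3) vanishes.

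In the other two cases $E_0\le M+2$, so that
$$E_1-E_0=(M^*-M)\frac{M^*+M}{E_1+E_0}\ge1.$$
Also $\Theta\le E_0+2$, so Lemma A.2 applies. Its part (a) gives $|\lambda_0-E_0|\le Ce^{-\delta T}$.

If $E_1\ge M+\mu+\delta$, part (a) also gives $\lambda_1\ge M+\mu$.

If $E_1<M+\mu+\delta$, part (b) gives $|\lambda_1-E_1|\le Ce^{-\delta T}$ and $\lambda_2\ge\Theta-C/T\ge M+\mu$.

In every case (1.3) holds with $c=\delta/2$. $\square$

## Appendix A. Power sums

All constants in this appendix are absolute.

**Lemma A.1.** *Let $x_0\ge x_1\ge\dots\ge0$ and $p_s=\sum_ix_i^s$. If $|p_1-1|$ and $|p_2-1|$ are at most $\eta\le\frac14$, then*
$$|x_0-1|\le2\eta,\qquad\sum_{i\ge1}x_i\le3\eta.$$
*If also $|p_3-1|\le\eta^3$, then $|x_0-1|\le28\eta^3$.*

*Proof.* We have $1-2\eta\le p_2/p_1\le x_0\le p_1\le1+\eta$, and $\sum_{i\ge1}x_i=p_1-x_0$. For the last claim, $|x_0-1|\le|x_0^3-1|\le\eta^3+(3\eta)^3$. $\square$

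**Lemma A.2.** *Let $\lambda_0\le\lambda_1\le\cdots$, $T\ge1$, $E^*\ge E+1$ and $\Theta\le E+2$. Assume that*
$$\Big|\sum_ie^{-t\lambda_i}-e^{-tE}-e^{-tE^*}\Big|\le e^{-t\Theta}\qquad(t=T,2T,3T).$$
*Put $\eta=e^{-T(E^*-E)}+e^{-T(\Theta-E)}$ and $\eta^*=e^{-T(\Theta-E^*)}$.*

*(a) If $\eta$ is small enough, then*
$$|\lambda_0-E|\le C\eta^3,\qquad\sum_{i\ge1}e^{-T\lambda_i}\le C\big(e^{-TE^*}+e^{-T\Theta}\big).$$

*(b) If $\eta^*$ is small enough, then*
$$|\lambda_0-E|\le Ce^{-3T},\qquad|\lambda_1-E^*|\le C\eta^*,\qquad\sum_{i\ge2}e^{-T\lambda_i}\le Ce^{-T\Theta}.$$

*Proof.* For (a), apply Lemma A.1 to $x_i=e^{-T(\lambda_i-E)}$. It gives in particular $x_0=1+O(\eta^3)$.

For (b), note that $0<\Theta-E^*\le1\le E^*-E$. Hence $\eta\le2e^{-T(E^*-E)}\le2\min(\eta^*,e^{-T})$, and (a) applies. Subtracting the term $i=0$, we get for $s=1,2$
$$\sum_{i\ge1}e^{-sT(\lambda_i-E^*)}=1+O\big(\eta^*+e^{sT(E^*-E)}\eta^3\big)=1+O(\eta^*).$$
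Now apply Lemma A.1 to the sequence $\big(e^{-T(\lambda_i-E^*)}\big)_{i\ge1}$. $\square$
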